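\documentclass[10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\Lp}[2]{\norm{#1}_{L^{#2}}}
\newcommand{\jb}[1]{\langle #1 \rangle}
\newcommand{\ip}[2]{\left( #1 , #2 \right)}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\D}{\abs{\nabla}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Proj}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
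\theoremstyle{remark}
\newtheorem*{plainremarks}{Remarks}

\title{Asymptotic completeness of the radiation field\\
for Klein-Gordon-Maxwell in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every finite energy solution of the massive Klein-Gordon-Maxwell system on $\R^{1+3}$, we show that the electromagnetic field approaches a solution of the vacuum Maxwell equations in the energy norm as $t \to \pm\infty$. No smallness, symmetry, spatial decay or extra regularity is assumed. The main step is that the radiation emitted in two adjacent time intervals is almost orthogonal, however long the intervals are. To prove this we use the analytic dependence of the Morawetz functional on the velocity of the observer.
\end{abstract}

\section{Introduction}

\subsection{The massive Klein-Gordon-Maxwell system}

A charged scalar field $\phi : \R^{1+3} \to \C$ and a real potential $A_\mu$ solve the Klein-Gordon-Maxwell (KGM) system if
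\begin{equation}\label{KGM}
  D^\mu D_\mu \phi = \phi, \qquad
  \partial^\nu F_{\mu\nu} = J_\mu := \Im\left(\phi \overline{D_\mu\phi}\right),
\end{equation}
where $D_\mu = \partial_\mu + iA_\mu$ and $F_{\mu\nu} = \partial_\mu A_\nu - \partial_\nu A_\mu$. Points of spacetime are written $z = (t,x)$, the metric is $g = \operatorname{diag}(-1,1,1,1)$, and $\square = -\partial_t^2 + \Delta$. The mass and the speed of light $c$ have been scaled to $1$. The normalization of \cite{BMS} is recovered by passing to $c^2(A_\mu,\phi)(c^2t,cx)$.

Let $\A,\bD,\J$ be the spatial parts of $A_\mu,D_\mu,J_\mu$, and let $\E = \nabla A_0 - \partial_t\A$ and $\B = \curl\A$. We work in the Coulomb gauge $\dv\A = 0$, where Maxwell's equations become
\begin{equation}\label{Coulomb}
  -\Delta A_0 = J_0, \qquad (\partial_t^2 - \Delta)\A = \Proj\J .
\end{equation}
Here $\Proj = \D^{-2}\curl\curl$ is the Leray projection. The energy-momentum tensor is
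$$
  T_{\mu\nu} = \Re\left(D_\mu\phi\overline{D_\nu\phi}\right)
  - \tfrac12 g_{\mu\nu}\left(D^\alpha\phi\overline{D_\alpha\phi} + \abs{\phi}^2\right)
  + F_{\mu\alpha}{F_\nu}^\alpha - \tfrac14 g_{\mu\nu}F_{\alpha\beta}F^{\alpha\beta}.
$$
The energy density $e = T^{00}$ and the momentum density $\bp = (T^{0j})$ are
\begin{equation}\label{densities}
\begin{split}
  e &= \tfrac12\left(\abs{D_0\phi}^2 + \abs{\bD\phi}^2 + \abs{\phi}^2 + \abs{\E}^2 + \abs{\B}^2\right),
  \\
  \bp &= \E\times\B - \Re\left(D_0\phi\,\overline{\bD\phi}\right).
\end{split}
\end{equation}

We rely on the theorem of Klainerman and Machedon \cite{KM}, which is adapted to positive mass in the appendix of \cite{BMS}. Given data $(\phi,\partial_t\phi) \in H^1\times L^2$ and divergence free data $(\A,\partial_t\A) \in \dot H^1\times L^2$, it provides a global solution with
\begin{equation}\label{regularity}
  A_0,\A \in C(\R;\dot H^1), \qquad \phi \in C(\R;H^1), \qquad
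  \partial_t\A,\ \partial_t\phi \in C(\R;L^2).
\end{equation}
On compact time intervals this solution is a limit of smooth solutions in the norms \eqref{regularity}. We call it a \emph{finite energy solution}. Its energy $\En = \int e\,dx$ is constant, and the identities
\begin{equation}\label{identities}
  \partial_\mu T^{\mu\nu} = 0, \qquad
  \tfrac12\square\abs{\phi}^2 = D^\alpha\phi\overline{D_\alpha\phi} + \abs{\phi}^2
\end{equation}
hold in the sense of distributions.

\subsection{Main result}

Bechouche, Mauser and Selberg \cite{BMS}, and independently Masmoudi and Nakanishi \cite{MN}, showed that on a bounded time interval the matter decouples from the radiation as $c \to \infty$, and then obeys a Schr\"odinger-Poisson system. We keep $c$ fixed and ask whether the radiation separates from the matter as $t \to \infty$. It does, for every solution in the energy space.

By a \emph{vacuum field} we mean a divergence free pair $(\E,\B) \in C(\R;L^2)$ with $\partial_t\E = \curl\B$ and $\partial_t\B = -\curl\E$.

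\begin{theorem}\label{Main}
Let $(A_\mu,\phi)$ be a finite energy solution of \eqref{KGM}. There is a unique vacuum field $(\E_{\rm out},\B_{\rm out})$ such that
\begin{equation}\label{scattering}
  \Lp{\E(t) - \E_{\rm out}(t)}{2} + \Lp{\B(t) - \B_{\rm out}(t)}{2} \longrightarrow 0
  \quad\text{as}\quad t \longrightarrow +\infty,
\end{equation}
and likewise a unique vacuum field $(\E_{\rm in},\B_{\rm in})$ for $t \to -\infty$.

Moreover, given $\En_0,\varepsilon > 0$ there is a number $N = N(\En_0,\varepsilon)$ with the following property. For every solution with $\En \le \En_0$, the time axis is a union of at most $N$ intervals, on each of which $(\Proj\E,\B)$ stays within $L^2$ distance $\varepsilon$ of a single vacuum field.
\end{theorem}

\begin{plainremarks}
(i) The convergence \eqref{scattering} is global in space and holds in the energy norm itself. Thus no electromagnetic energy migrates to infinite or to zero frequency, and none lags behind the light cone: by Huygens' principle,
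$$
  \lim_{r\to\infty}\ \limsup_{t\to\infty}\int_{\abs{\abs{x}-t} > r}\left(\abs{\E}^2 + \abs{\B}^2\right)dx = 0 .
$$

\medskip\noindent
(ii) Time translations preserve the energy, so \eqref{scattering} cannot have a rate depending only on $\En$. The second part of the theorem is the uniform statement that replaces such a rate.

\medskip\noindent
(iii) The proof also gives $\Lp{A_\mu\phi}{2} \to 0$. Hence the energy splits asymptotically into two free energies:
$$
  \En = \tfrac12\int\left(\abs{\E_{\rm out}}^2 + \abs{\B_{\rm out}}^2\right)dx
  + \lim_{t\to\infty}\tfrac12\int\left(\abs{\partial_t\phi}^2 + \abs{\nabla\phi}^2 + \abs{\phi}^2\right)dx .
$$

\medskip\noindent
(iv) We do not obtain an asymptotic profile for $\phi$. The scalar field feels the long range Coulomb force and needs a phase correction even for small data \cite{Chen}. Its modified scattering for general large data is not settled here.
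\end{plainremarks}

\medskip

The closest earlier results on the asymptotics of the Cauchy problem for \eqref{KGM} are perturbative, and use weighted Sobolev spaces of higher order. Psarelli \cite{Ps1} treated small, essentially compactly supported data, and Klainerman, Wang and Yang \cite{KWY} removed the support condition. Fang, Wang and Yang \cite{FWY} allowed a large Maxwell field together with a small scalar field. Chen \cite{Chen} found the precise asymptotics of small solutions and solved the problem of scattering from infinity. For large data, Morawetz identities were used by Glassey and Strauss \cite{GS} to exclude lumps, and an integrated local energy estimate is given in \cite{Ps2}. The massless system, which is conformally invariant, was treated for large weighted data by Yang and Yu \cite{YY}.

The mechanism behind Theorem \ref{Main} is easiest to see in a linear example.

\subsection{Model case: A source at rest}

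Let $u$ be a real solution of $(\partial_t^2 - \Delta)u = f$, where $f$ is supported in $\abs{x} \le 1$. Suppose that $u$ has bounded energy and that $\Lp{f(t)}{2} \to 0$, with no rate. Scattering means convergence in $L^2$ of $w(t) = e^{-it\D}(\partial_tu + i\D u)$. Since $w' = e^{-it\D}f$ need not be integrable, we look instead at the $L^2$ inner product
\begin{equation}\label{GammaDef}
  \Gamma(t_1,t,t_2) = \ip{w(t) - w(t_1)}{\,w(t_2) - w(t)}, \qquad t_1 < t < t_2 .
\end{equation}
Its real part is $\int_{t_1}^t\int_t^{t_2}\ip{\cos((s'-s)\D)f(s)}{f(s')}ds'\,ds$. By Huygens' principle the integrand vanishes for $s' - s > 2$, so $\Re\Gamma \to 0$ as $t \to \infty$, uniformly in $t_1,t_2$. A bounded curve with almost orthogonal increments must converge:

\begin{lemma}\label{Hilbert}
Let $w$ be a continuous map from a closed interval $I$, possibly unbounded, to a Hilbert space. Suppose that $\norm{w} \le B$ and that $\abs{\Re\Gamma(t_1,t,t_2)} \le \varepsilon^2/4$ for all $t_1 < t < t_2$ in $I$. Then $I$ is a union of at most $2 + 16B^2/\varepsilon^2$ intervals, on each of which $w$ stays within $\varepsilon$ of one of its values.
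\end{lemma}

\begin{proof}
Pick $s_0 \in I$, and let $s_{k+1}$ be the first time after $s_k$, if there is one, at which $\norm{w(s_{k+1}) - w(s_k)} = \varepsilon$. Then
$$
  \norm{w(s_{k+1}) - w(s_0)}^2 \ge \norm{w(s_k) - w(s_0)}^2 + \varepsilon^2/2,
$$
so the construction stops after at most $8B^2/\varepsilon^2$ steps. Argue in the same way to the left of $s_0$.
\end{proof}

The pairing \eqref{GammaDef} of a past and a future Duhamel integral is a form of the double Duhamel argument of \cite{CKSTT,Tao}.

\subsection{A priori bounds}

From now on $(A_\mu,\phi)$ is a finite energy solution with $\En \le \En_0$, and $\Gamma$ is defined by \eqref{GammaDef} with
\begin{equation}\label{wDef}
  w(t) = e^{-it\D}\left(\partial_t\A + i\D\A\right)(t).
\end{equation}
Thus $w \in C(\R;L^2)$ and $\Lp{w}{2}^2 = \Lp{\Proj\E}{2}^2 + \Lp{\B}{2}^2 \le 2\En_0$. By \eqref{Coulomb},
\begin{equation}\label{wEq}
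  w'(t) = e^{-it\D}\Proj\J(t) \quad\text{in } H^{-1}.
\end{equation}
The following estimate is the core of the paper.

\begin{theorem}\label{Orth}
For every $\varepsilon > 0$ there is $\delta = \delta(\En_0,\varepsilon) > 0$ such that $\abs{\Gamma(t_1,t,t_2)} \le \varepsilon$ whenever
$$
  t_2 - t_1 \le \delta \qquad\text{or}\qquad \sup_{t_1\le s\le t_2}\Lp{\phi(s)}{3} \le \delta .
$$
\end{theorem}

In contrast with the model case, the source $\J$ is spread over all of space, and waves emitted in the past do meet matter in the future. The energy flux through light cones bounds the contribution of each dyadic range $s' - s \sim R$ by a constant, so the sum over $R$ diverges logarithmically. We gain from the fact that a free massive field does not radiate: its current is not resonant with light waves. This gain is proportional to a power of the mean size of $\phi$. Mere decay of $\phi$ is therefore not enough. We need a rate which beats every power of $\log R$, on every interval of length $R$. Part (i) of the next theorem provides one.

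\begin{theorem}\label{Apriori}
There are $C,\kappa > 0$, depending only on $\En_0$, such that the following hold.
\begin{enumerate}
\item[(i)] For every interval $I$ of length $T \ge 1$,
$$
  \frac1T\int_I\Lp{\phi(t)}{3}\,dt \le C\exp\left(-\kappa(\log T)^{1/5}\right).
$$
\item[(ii)] For every $\varepsilon > 0$, the set $\{t : \Lp{\phi(t)}{3} \ge \varepsilon\}$ can be covered by a finite number of unit intervals, and this number is bounded in terms of $\En_0$ and $\varepsilon$.
\end{enumerate}
\end{theorem}

The proof counts points of concentration by means of causality and a Morawetz estimate, in the spirit of Bourgain \cite{Bo} and Nakanishi \cite{Na}. The rate comes from the following observation. To each point $z$ of spacetime we attach the Morawetz functional of an observer passing through $z$, regarded as a function of the observer's velocity. These functions are analytic and uniformly bounded, so only few of them can be far apart from each other. But two timelike separated points of concentration give functions that are far apart, as one sees by taking the observer who travels from one point to the other.

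Section \ref{FluxSection} contains the flux estimates and section \ref{MorawetzSection} the Morawetz estimates. Theorems \ref{Apriori}, \ref{Orth} and \ref{Main} are proved in sections \ref{AprioriSection}, \ref{BilinearSection} and \ref{FinalSection}, respectively.

\begin{notation}\
\begin{itemize}
\item The constants $C,\kappa > 0$, and those implicit in $\lesssim$ and $\sim$, may depend on $\En_0$ and may differ from one occurrence to the next.
\item For $T \ge 1$, $\sigma(T)$ stands for $\exp(-\kappa(\log T)^{1/5})$. A positive power of $\sigma$ is again of this form. Note that $1/T \lesssim \sigma(T)$ and $\sum_{j\ge0}\sigma(2^j) < \infty$.
\item $\jb{\xi} = (1 + \abs{\xi}^2)^{1/2}$, and $B(z,r)$ is the Euclidean ball in $\R^{1+3}$.
\item $\chi$ is a smooth nonincreasing function on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We set $\beta(r) = \chi(r) - \chi(2r)$. The letters $\lambda,R$ denote numbers in $2^{\mathbb Z}$, and $P_\lambda = \beta(\D/\lambda)$, $\lambda_* = \max(\lambda,1/\lambda)$.
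\end{itemize}
\end{notation}

\subsection{Some inequalities}

The diamagnetic inequality $\abs{\partial_\mu\abs{\phi}} \le \abs{D_\mu\phi}$ and Sobolev embedding give $\Lp{\phi}{p} \lesssim 1$ for $2 \le p \le 6$. Also $\Lp{\A}{6} \lesssim \Lp{\B}{2} \lesssim 1$. It follows that, at each time,
\begin{equation}\label{basic}
  \norm{\phi}_{H^1} + \Lp{\J}{1} \lesssim 1, \qquad
  \Lp{A_0}{6} + \Lp{\nabla A_0}{2} + \Lp{J_\mu}{6/5} \lesssim \Lp{\phi}{3},
\end{equation}
where we used \eqref{Coulomb} and $L^{6/5} \subset \dot H^{-1}$ to bound $A_0$.

For $0 < \eta \le 1$, call $z \in \R^{1+3}$ an \emph{$\eta$-point} if $\int_{B(z,2)}\abs{\phi}^2\,dx\,dt \ge \eta$. A set of points is \emph{separated} if their time coordinates differ pairwise by at least $1$.

\begin{lemma}\label{Concentration}
If $0 < \varepsilon \le 1$ and $\Lp{\phi(t)}{3} \ge \varepsilon$, then there is an $\eta$-point of the form $(t,x)$, with $\eta = \varepsilon^9/C$.
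\end{lemma}

\begin{proof}
On a unit cube $Q$ we have $\norm{\phi}_{L^3(Q)}^3 \lesssim \norm{\phi}_{L^2(Q)}\norm{\phi}_{H^1(Q)}^2$. Summing over a tiling of $\R^3$, we find a cube with $\norm{\phi(t)}_{L^2(Q)} \gtrsim \varepsilon^3$. Since $\Lp{\partial_t\abs{\phi}}{2} \lesssim 1$, this lower bound persists, up to a factor $2$, for a time $\sim \varepsilon^3$. Take $x$ to be the center of $Q$.
\end{proof}

Let $k_\lambda(t,x)$ and $\bK_\lambda(t,x)$ be the convolution kernels of $\D^{-2}P_\lambda e^{it\D}$ and $\Proj P_\lambda e^{it\D}$. The first is radial in $x$. The second is the symmetric matrix $\bK_\lambda = \nabla^2k_\lambda - (\Delta k_\lambda)I$.

\begin{lemma}\label{Kernel}
Let $t > 0$, $r = \abs{x}$, $\omega = x/r$ and $b \in \C^3$. Then
\begin{align}
  \label{kernel1}
  \abs{\nabla^jk_\lambda(t,x)} &\lesssim \lambda^{1+j}\jb{\lambda t}^{-1}\jb{\lambda(t-r)}^{-2} \qquad (j = 0,1,2),
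  \\
  \label{kernel2}
  \abs{\bK_\lambda(t,x)b} &\lesssim \frac{\lambda^2}{t}\jb{\lambda(t-r)}^{-2}\abs{\omega\times b} + \frac{\lambda}{t^2}\abs{b}.
\end{align}
\end{lemma}

\begin{proof}
By scaling we may take $\lambda = 1$. Polar coordinates give $k_1 = r^{-1}[G(t+r) - G(t-r)]$ with $G$ a Schwartz function. This implies \eqref{kernel1} for $r \ge 1$. For $r \le 1$, integration by parts in $\abs{\xi}$ gives rapid decay in $t$. Next, with primes denoting $\partial_r$,
$$
  \bK_1 = -\left(k_1'' + k_1'/r\right)(I - \omega\otimes\omega) - (2k_1'/r)\,\omega\otimes\omega .
$$
Both $k_1''$ and $k_1'/r$ are eigenvalues of $\nabla^2k_1$, which takes care of the first term. Finally $\abs{k_1'/r} \lesssim t^{-2}$, by \eqref{kernel1} with $j = 1$ if $r \ge t/2$, and with $j = 2$ if $r \le t/2$.
\end{proof}

\section{Energy conservation and flux bounds}\label{FluxSection}

\begin{lemma}\label{Flux}
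Let $f : \R^3 \to \R$ be $1$-Lipschitz, and let $\zeta \ge 0$ be integrable on $\R$. Then
\begin{gather}
  \label{flux1}
  \iint\zeta(t - f(x))\,(e - \bp\cdot\nabla f)\,dx\,dt \le \En_0\Lp{\zeta}{1},
  \\
  \label{flux2}
  \iint\zeta(t - f(x))\left(\abs{\bD\phi + \nabla f\,D_0\phi}^2 + \abs{\phi}^2 + \abs{\phi}^4\right)dx\,dt \lesssim \Lp{\zeta}{1}.
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{densities}, for every $\nu \in \R^3$ with $\abs{\nu} \le 1$,
\begin{equation}\label{positivity}
  e - \bp\cdot\nu \ge \tfrac12\left(\abs{\bD\phi + \nu D_0\phi}^2 + \abs{\phi}^2\right).
\end{equation}
The integrand in \eqref{flux1} is thus nonnegative, and it suffices to consider continuous, compactly supported $\zeta$. Let $Z(s) = \int_{-\infty}^s\zeta$. Since $\partial_te + \dv\bp = 0$, the $x$-integral in \eqref{flux1} is the time derivative of $\int Z(t - f(x))\,e\,dx$. The latter takes values in $[0,\En_0\Lp{\zeta}{1}]$, and \eqref{flux1} follows.

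Together with \eqref{positivity}, this bounds the first two terms in \eqref{flux2}. For the third, put $u_s(x) = \abs{\phi}(s + f(x),x)$. The function $\abs{\phi}$ lies in $H^1_{\rm loc}(\R^{1+3})$ and the change of variables is bi-Lipschitz, so the chain rule gives $\abs{\nabla u_s} \le \abs{\bD\phi + \nabla f\,D_0\phi}$ almost everywhere. As $\zeta$ is arbitrary, $\norm{u_s}_{H^1}^2 \le 2\En_0$ for almost every $s$. Now use $H^1 \subset L^4$.
\end{proof}

In the next two sections it is convenient to smooth at unit scale. Fix $0 \le \psi \in C_c^\infty(\R^{1+3})$ with integral $1$, strictly positive on the closure of $B(0,4)$. A tilde denotes convolution with $\psi$, and we set $\rho = \psi * \abs{\phi}^2$. The functions $\widetilde T^{\mu\nu}$ and $\rho$, and each of their derivatives, are bounded in $L^1_x\cap L^\infty_x$ uniformly in $t$. Moreover,
\begin{equation}\label{rhoLower}
  \rho \gtrsim \eta \ \text{ on } B(z,2) \quad\text{if $z$ is an $\eta$-point.}
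\end{equation}

\section{Morawetz estimates along timelike lines}\label{MorawetzSection}

\subsection{The monotone functional}

We first write the Morawetz identity \cite{Mo,GS} for a moving observer. Let $U$ be a future directed unit timelike vector, and set
$$
  a_U(Y) = \left(g(Y,Y) + g(U,Y)^2\right)^{1/2}, \qquad Y \in \R^{1+3}.
$$
In the rest frame of $U$ this is the distance to the time axis. Hence $\square a_U = 2/a_U$, and $\square^2a_U$ is $-8\pi$ times the proper time measure on the line $\R U$. For $z = (t,x)$, put $a = a_U(\cdot - z)$ and
$$
  X^\mu = \widetilde T^{\mu\nu}\partial_\nu a + \tfrac14\left(\partial^\mu\rho\,\square a - \rho\,\partial^\mu\square a\right),
  \qquad
  \M(z,U) = \int_{\R^3}X^0(t,x+y)\,dy .
$$
Explicitly,
\begin{equation}\label{Mformula}
  \M(z,U) = \int_{\R^3}\left(\widetilde T^{0\nu}\partial_\nu a + \frac{\partial^0\rho}{2a} + \frac{\rho\,\partial^0a}{2a^2}\right)(t,x+y)\,dy,
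\end{equation}
where, with $Y = (0,y)$,
\begin{equation}\label{aFormula}
  a = \left(\abs{y}^2 + g(U,Y)^2\right)^{1/2}, \qquad
  \partial_\nu a = \frac{Y_\nu + g(U,Y)U_\nu}{a}.
\end{equation}

\begin{lemma}\label{Morawetz}
For $s > 0$,
$$
  \M(z + sU,U) - \M(z,U) \ge 2\pi\int_0^s\rho(z + \tau U)\,d\tau .
$$
\end{lemma}

\begin{proof}
By \eqref{identities}, $T_{\mu\nu} = \Theta_{\mu\nu} - \frac14g_{\mu\nu}\square\abs{\phi}^2$, where $\Theta_{\mu\nu}$ is the sum of $\Re(D_\mu\phi\overline{D_\nu\phi})$ and the Maxwell part of $T_{\mu\nu}$. Therefore
$$
  \partial_\mu X^\mu = \widetilde\Theta^{\mu\nu}\partial_\mu\partial_\nu a - \tfrac14\rho\,\square^2a .
$$
In the rest frame of $U$, the Hessian of $a$ is purely spatial and has the form $a^{-1}(\delta_{jk} - \omega_j\omega_k)$ with $\abs{\omega} = 1$. In that frame, at every point and for every unit vector $\omega$,
$$
  \Theta^{jk}(\delta_{jk} - \omega_j\omega_k) = \abs{\omega\times\bD\phi}^2 + (\omega\cdot\E)^2 + (\omega\cdot\B)^2 \ge 0 .
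$$
This inequality survives averaging, so $\partial_\mu X^\mu \ge -\frac14\rho\,\square^2a$. Integrate between the times of $z$ and $z + sU$, which is allowed since $X^\mu \in C(\R;L^1)$. The two points define the same function $a$, and the lemma follows.
\end{proof}

\subsection{Dependence on the velocity}

Write $U_v = (1 - v\cdot v)^{-1/2}(1,v)$. Fix $v_1 \in (0,1)$; in this subsection constants may also depend on $v_1$. Let $\Lambda$ be a Lorentz boost with Lorentz factor $\gamma$. Its Euclidean operator norm is at most $2\gamma$.

\begin{lemma}\label{Entropy}
For $0 < \theta \le 1$, spacetime can be divided into at most $\exp(C\log^4(2\gamma/\theta))$ classes such that, for $z,z'$ in the same class,
$$
  \sup_{\abs{v}\le v_1}\abs{\M(z,\Lambda U_v) - \M(z',\Lambda U_v)} \le \theta .
$$
\end{lemma}

\begin{proof}
We claim that there is $r = r(v_1) > 0$ such that, for each real $v_0$ with $\abs{v_0} \le v_1$, the function $v \mapsto \M(z,\Lambda U_v)$ extends holomorphically to the ball $\abs{v - v_0} < r$ in $\C^3$, and is bounded there by $C\gamma$.

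Let $Y = (0,y) \ne 0$, and let $a_0$ be the value of $a$ in \eqref{aFormula} for $U = \Lambda U_{v_0}$. Then $a_0 \ge \abs{y}$ and $a_0 \ge \abs{g(\Lambda U_{v_0},Y)}$. The vector $\Lambda^{-1}Y = (s,y')$ is spacelike, so by Lorentz invariance
$$
  a_0 = a_{U_{v_0}}(s,y') = a_{U_{v_0}}(0,y' - sv_0) \ge (1 - v_1)\abs{y'} \gtrsim \abs{\Lambda^{-1}Y}.
$$
For complex $v$ with $\abs{v - v_0} < r$ and $r$ small, it follows that
$$
  \abs{g(\Lambda U_v,Y) - g(\Lambda U_{v_0},Y)} = \abs{g(U_v - U_{v_0},\Lambda^{-1}Y)} \le Cra_0 .
$$
Decreasing $r$, we get $\abs{a^2 - a_0^2} \le a_0^2/2$ for $U = \Lambda U_v$. The expressions \eqref{aFormula} are then holomorphic in $v$, with $\abs{a} \gtrsim \abs{y}$ and $\abs{\partial_\nu a} \lesssim \gamma$. The claim follows from \eqref{Mformula}, since $\abs{y}^{-1},\abs{y}^{-2} \in L^1 + L^\infty$.

The rest is the classical entropy bound for analytic functions \cite{KT}. Cover the real ball $\abs{v} \le v_1$ by $C$ polydiscs of radius $r/8$ with centers $v_0$ in that ball. Around each center expand
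$$
  \M(z,\Lambda U_v) = \sum_{\alpha\in\mathbb N_0^3}c_\alpha(z)\left(\frac{2(v - v_0)}{r}\right)^\alpha .
$$
Cauchy's inequalities give $\abs{c_\alpha} \le C\gamma$, and on the polydisc the monomials are bounded by $4^{-\abs{\alpha}}$. Hence there is $d \lesssim \log(2\gamma/\theta)$ for which the terms with $\abs{\alpha} > d$ sum to at most $\theta/4$. Classify the points $z$ by the real and imaginary parts of the $c_\alpha(z)$ with $\abs{\alpha} \le d$, at all the centers, rounded down to multiples of $\theta/10$. Two truncated series in the same class differ by at most $\sqrt2\,(4/3)^3\theta/10 < \theta/2$. There are at most $(C\gamma/\theta)^{C(d+1)^3}$ classes.
\end{proof}

Call a set \emph{$(\Lambda,v_1)$-slow} if the difference of any two of its points is a multiple of $\Lambda U_v$ for some $\abs{v} \le v_1$.

\begin{proposition}\label{Packing}
A separated, $(\Lambda,v_1)$-slow set of $\eta$-points has at most $\exp(C\log^4(2\gamma/\eta))$ elements.
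\end{proposition}

\begin{proof}
Let $z$ and $z' = z + sU$ be two of the points, with $s > 0$, $U = \Lambda U_v$ and $\abs{v} \le v_1$. By separation $s \ge 1/U^0 \gtrsim 1/\gamma$, and $z + \tau U \in B(z,2)$ for $0 \le \tau \le 1/U^0$. Lemma \ref{Morawetz} and \eqref{rhoLower} give $\M(z',U) - \M(z,U) \gtrsim \eta/\gamma$. If $\theta$ is a small multiple of $\eta/\gamma$, each class in Lemma \ref{Entropy} therefore contains at most one of the points.
\end{proof}

\section{Global-in-time a priori bounds}\label{AprioriSection}

\subsection{Causal chains}

Write $(t,x) \prec (t',x')$ if $t' - t - \abs{x' - x} \ge 1$. This is a strict partial order. A chain need not be slow in any frame, but a long chain which is not too sparse has a large slow subset. Let $v_* < 1$ be the speed with Lorentz factor $16$.

\begin{lemma}\label{Chain}
Let $m \ge 1$ be an integer and $Q \ge 1$. Let $z_0 \prec \dots \prec z_n$, where $z_i = (t_i,x_i)$, and suppose that
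$$
  t_n - t_0 \le Qn, \qquad n \ge (2Q)^m .
$$
Then the chain contains a $(\Lambda,v_*)$-slow set of $2^{m-1}$ points, for some boost $\Lambda$ with $\gamma \le Q$.
\end{lemma}

\begin{proof}
For $i < j$ let $\tau_{ij}$ be the proper time from $z_i$ to $z_j$. We have $t_j - t_i - \abs{x_j - x_i} \ge j - i$, so
\begin{equation}\label{properTime}
  \tau_{ij}^2 \ge (j - i)(t_j - t_i) \ge (j - i)^2 .
\end{equation}
Choose $i < j$ to minimize $\tau_{ij}(j - i)^{-1-1/m}$, and set $L = j - i$, $\tau = \tau_{ij}$. Comparison with the pair $(0,n)$ gives
$$
  L^{-1/m} \le \tau L^{-1-1/m} \le Qn^{-1/m} \le \tfrac12 .
$$
Hence $L \ge N := 2^m$ and $\tau/L \le Q$. Let $\Lambda$ be the boost taking $(\tau,0)$ to $z_j - z_i$. By \eqref{properTime}, $\gamma = (t_j - t_i)/\tau \le \tau/L \le Q$.

Put $d = \lfloor L/N\rfloor \ge L/(2N)$, and $y_k = z_{i+kd}$ for $0 \le k \le N$. By minimality, the proper time from $y_k$ to $y_l$, for $k < l$, is at least
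\begin{equation}\label{lowerProper}
  \tau\left(\frac{l - k}{2N}\right)^{1+1/m} \ge \frac{(l - k)\tau}{8N},
\end{equation}
because $(2N)^{1/m} \le 4$.

Let $s_k$ be the time coordinate of $\Lambda^{-1}y_k$. These numbers increase, and $s_N - s_0 \le \tau$. So the sequence $b_k = s_k - 2k\tau/N$ drops by at most $2\tau/N$ in each step, while $b_N \le b_0 - \tau$. It therefore attains a new minimum at $N/2$ or more indices. For two such indices $k < l$ we have $b_l \le b_k$, that is, $s_l - s_k \le 2(l - k)\tau/N$. By \eqref{lowerProper}, the segment from $\Lambda^{-1}y_k$ to $\Lambda^{-1}y_l$ has Lorentz factor at most $16$.
\end{proof}

\subsection{Proof of Theorem \ref{Apriori}(i)}

Let $S$ be a separated set of $\eta$-points with times in $I$. We claim that
\begin{equation}\label{count}
  \#S \lesssim \eta^{-2}\,T\sigma(T).
\end{equation}

Consider a chain $z_0 \prec \dots \prec z_n$ in $S$ with $n \ge 1$, and put $Q = T/n \ge 1$. For $m = \lceil C\log^4(2Q/\eta)\rceil$ with $C$ large, the conclusion of Lemma \ref{Chain} would contradict Proposition \ref{Packing}. Hence $n < (2Q)^m$, and so
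$$
  \log T = \log(nQ) \lesssim \log^5(2Q/\eta).
$$
This says that $2Q/\eta \ge 1/\sigma(T)$. Thus every chain in $S$ has $\lesssim \eta^{-1}T\sigma(T)$ elements.

Consider next an antichain $\{(t_i,x_i)\}$ in $S$. The function $f(x) = \min_i(t_i + \abs{x - x_i})$ is $1$-Lipschitz and satisfies $t_j - 1 < f(x_j) \le t_j$ for each $j$. The balls $B((t_j,x_j),2)$ therefore lie in $\{\abs{t - f(x)} \le 5\}$, and they have bounded overlap because $S$ is separated. By \eqref{flux2}, the antichain has $\lesssim \eta^{-1}$ elements.

Sort the points of $S$ by the length of the longest chain ending at them. Each group is an antichain, so \eqref{count} follows from the two bounds.

Now let $0 < \varepsilon \le 1$, and take a maximal $1$-separated subset of $\{t \in I : \Lp{\phi(t)}{3} \ge \varepsilon\}$. Lemma \ref{Concentration} and \eqref{count} show that the latter set has measure $\lesssim \varepsilon^{-18}T\sigma(T)$. Consequently
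$$
  \frac1T\int_I\Lp{\phi(t)}{3}\,dt \lesssim \varepsilon + \varepsilon^{-18}\sigma(T),
$$
and we take $\varepsilon = \sigma(T)^{1/19}$. \qed

\subsection{Proof of Theorem \ref{Apriori}(ii)}

We need a second monotone quantity, for pairs of points whose separation is nearly null or spacelike. For a unit vector $\omega$, set
$$
  h_\omega(t,u) = \int_{t - \omega\cdot x < u}\left(\widetilde e - \omega\cdot\widetilde\bp\right)(t,x)\,dx \in [0,2\En_0].
$$
This is nondecreasing in $u$. It is nonincreasing in $t$, because \eqref{identities} gives
$$
  \partial_th_\omega = -\int_{t - \omega\cdot x = u}\widetilde T_{\mu\nu}\ell^\mu\ell^\nu\,dS(x), \qquad \ell = (1,\omega),
$$
and $T_{\mu\nu}\ell^\mu\ell^\nu \ge 0$ for null $\ell$. Averaging \eqref{flux1} over translates of $f(x) = \omega\cdot x$ gives
\begin{equation}\label{slab}
  \int_\R\left[h_\omega(t,u + r) - h_\omega(t,u)\right]dt \le \En_0r \qquad (r > 0).
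\end{equation}
For $z = (t,x)$ put $H_\omega(z) = h_\omega(t,t - \omega\cdot x)$. By \eqref{positivity} and \eqref{rhoLower}, there is a constant $b > 0$ such that at every $\eta$-point
\begin{equation}\label{jump}
  h_\omega(t,t - \omega\cdot x + 2) \ge H_\omega(z) + b\eta .
\end{equation}

Let $\delta = \min(1,b\eta/(4\En_0))$. Suppose that $z = (t,x)$ and $z' = (t + T,x')$ are $\eta$-points with $T \ge 2/\delta$ and $\omega\cdot(x' - x) \ge (1 - \delta)T$. With $u = t - \omega\cdot x$, we have $t + T - \omega\cdot x' + 2 \le u + 2\delta T$. By \eqref{jump}, monotonicity and \eqref{slab},
$$
  H_\omega(z') + b\eta \le \frac1T\int_t^{t+T}h_\omega(s,u + 2\delta T)\,ds \le H_\omega(z) + 2\delta\En_0 .
$$
Thus $H_\omega(z) - H_\omega(z') \ge b\eta/2$.

Choose a finite set $\Omega$ of unit vectors such that each $v \in \R^3$ with $\abs{v} \ge 1 - \delta/2$ satisfies $\omega\cdot v \ge 1 - \delta$ for some $\omega \in \Omega$. Let $S$ be a set of $\eta$-points whose times differ pairwise by at least $2/\delta$. Classify its points by the numbers $H_\omega(z)$, $\omega \in \Omega$, rounded down to multiples of $b\eta/4$. By the previous paragraph, each class is $(\mathrm{Id},1 - \delta/2)$-slow. Proposition \ref{Packing} now bounds $\#S$ in terms of $\En_0$ and $\eta$.

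We may assume $\varepsilon \le 1$. By Lemma \ref{Concentration}, a maximal $2/\delta$-separated subset of $\{t : \Lp{\phi(t)}{3} \ge \varepsilon\}$ then has cardinality bounded in terms of $\En_0$ and $\varepsilon$. This gives the required covering. \qed

\section{Bilinear estimates for the radiation}\label{BilinearSection}

\subsection{Dyadic estimates and proof of Theorem \ref{Orth}}

Fix $t_1 < t < t_2$. By \eqref{wEq}, $\Gamma = \sum_\lambda\sum_R\Gamma_{\lambda,R}$, where
\begin{equation}\label{GammaPiece}
  \Gamma_{\lambda,R} = \int_{I_-}\int_{I_+}\beta\Bigl(\frac{s' - s}{R}\Bigr)
  \ip{\Proj P_\lambda e^{i(s'-s)\D}\J(s)}{\J(s')}ds'\,ds
\end{equation}
and
$$
  I_- = [t_1,t]\cap[t - 2R,t], \qquad I_+ = [t,t_2]\cap[t,t + 2R].
$$
The integrand is continuous, since $\J \in C(\R;L^1)$. It is essential that $s$ and $s'$ lie on opposite sides of $t$, since this confines both to intervals of length at most $2R$.

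\begin{proposition}\label{Dyadic}
The following bounds hold uniformly in $t_1,t,t_2$:
\begin{align}
  \label{bound0}
  \abs{\Gamma_{\lambda,R}} &\lesssim \lambda^2\Bigl(\int_{I_-\cup I_+}\Lp{\phi(s)}{3}\,ds\Bigr)^2,
  \\
  \label{bound1}
  \abs{\Gamma_{\lambda,R}} &\lesssim \lambda_*^{-1}\min(1,\lambda R),
  \\
  \label{bound2}
  \abs{\Gamma_{\lambda,R}} &\lesssim \lambda_*^C\,\sigma(R) \qquad\text{for } R \ge 1.
\end{align}
\end{proposition}

Let us deduce Theorem \ref{Orth}. For $R \le 1$, \eqref{bound1} gives $\abs{\Gamma_{\lambda,R}} \lesssim \lambda_*^{-1/2}R^{1/2}$. For $R \ge 1$, a geometric mean of \eqref{bound1} and \eqref{bound2}, with small weight on the latter, gives $\abs{\Gamma_{\lambda,R}} \lesssim \lambda_*^{-1/2}\sigma(R)$. These majorants are summable in $(\lambda,R)$. So there is a finite set of pairs $(\lambda,R)$, depending only on $\En_0$ and $\varepsilon$, outside which the terms sum to at most $\varepsilon/2$. Under either hypothesis of the theorem, \eqref{bound0} bounds each remaining term by $C\lambda^2(1 + R)^2\delta^2$. Taking $\delta$ small proves Theorem \ref{Orth}.

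The bound \eqref{bound0} follows from \eqref{basic} and Bernstein's inequality from $L^{6/5}$ to $L^2$. The other two are proved below.

\subsection{Null form estimate: Proof of \eqref{bound1}}

At high frequency we use a structure exploited by Eardley and Moncrief \cite{EM}: each term in the curl of the current has a factor controlled by the flux through an arbitrary light cone. Since $[D_j,D_k] = iF_{jk}$,
$$
  \curl\J = \Im\left(\bD\phi\times\overline{\bD\phi}\right) - \abs{\phi}^2\B .
$$
This holds for $\phi \in H^1$ and $\A \in \dot H^1$ by density, and the right hand side lies in $L^1$. For a unit vector $\omega$, define
$$
  q_\omega = \abs{\omega\times\bD\phi}^2 + \abs{\phi}^2 + \abs{\phi}^4 .
$$
Every $b \in \C^3$ satisfies $\vert b\times\bar b\vert \le 2\abs{b}\abs{\omega\times b}$. Hence, for all $\omega$,
\begin{equation}\label{nullStructure}
  \abs{\J} + \abs{\curl\J} \lesssim (e\,q_\omega)^{1/2}, \qquad \abs{\omega\times\J} \le q_\omega .
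\end{equation}

For $z = (s,x)$ and $z' = (s',x')$, we now take
$$
  \omega = \frac{x' - x}{\abs{x' - x}}, \qquad W(z,z') = \jb{\lambda(s' - s - \abs{x' - x})}^{-2}.
$$
The functions $x' \mapsto s + \abs{x' - x}$ and $x \mapsto s' - \abs{x' - x}$ both have gradient $\omega$, and $\abs{\omega\times\bD\phi} \le \abs{\bD\phi + \omega D_0\phi}$. Applying \eqref{flux2} to each of them gives
\begin{equation}\label{Schur}
  \sup_z\int W(z,z')\,q_\omega(z')\,dz' + \sup_{z'}\int W(z,z')\,q_\omega(z)\,dz \lesssim \lambda^{-1}.
\end{equation}

The inner product in \eqref{GammaPiece} is equal to both
$$
  \iint\J(z')\cdot\bK_\lambda(z' - z)\J(z)\,dx\,dx'
$$
and
$$
  \iint k_\lambda(z' - z)\curl\J(z)\cdot\curl\J(z')\,dx\,dx' .
$$
Use the first form when $\lambda \le 1$ and the second when $\lambda > 1$. By \eqref{kernel1} and \eqref{nullStructure},
$$
  \abs{\Gamma_{\lambda,R}} \lesssim \frac{\min(\lambda^3,\lambda)}{\jb{\lambda R}}
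  \int_{s\in I_-}\int_{s'\in I_+}W(z,z')\left[e(z)q_\omega(z') + q_\omega(z)e(z')\right]dz'\,dz .
$$
In each of the two terms, first integrate the factor $q_\omega$ by \eqref{Schur}, and then integrate $e$ over a time interval of length at most $2R$. The result is
$$
  \abs{\Gamma_{\lambda,R}} \lesssim \min(\lambda^2,1)\,R\,\jb{\lambda R}^{-1},
$$
which is \eqref{bound1}.

\subsection{Non-resonance estimate: Proof of \eqref{bound2}}

Let $R \ge 1$. Since $\bK_\lambda$ is symmetric and even in $x$, we can write $\Gamma_{\lambda,R} = \int_{I_-}\int\J\cdot V\,dx\,ds$ with
$$
  V(s) = \int_{I_+}\beta\Bigl(\frac{s' - s}{R}\Bigr)\Proj P_\lambda e^{i(s'-s)\D}\J(s')\,ds' .
$$
By \eqref{kernel2}, the second inequality in \eqref{nullStructure}, and \eqref{Schur},
$$
  \abs{V(z)} \lesssim \frac{\lambda^2}{R}\int W(z,z')\,q_\omega(z')\,dz' + \frac{\lambda}{R^2}\int_{I_+}\Lp{\J(s')}{1}\,ds'
  \lesssim \frac\lambda R .
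$$
The function $R(\partial_s + i\D)V$ is given by the same formula as $V$, with $-\beta'$ in place of $\beta$, so it obeys the same bound. Therefore \eqref{bound2} follows from the next lemma, applied to $RV/(C\lambda)$.

\begin{lemma}\label{Nonresonance}
Let $R \ge 1$ and let $I$ be a compact interval of length at most $2R$. Let $V \in C^1(I;L^2)$ be a complex, divergence free vector field with spatial frequencies in $\lambda/2 \le \abs{\xi} \le 2\lambda$. Suppose that on $I\times\R^3$
$$
  \abs{V} \le 1, \qquad \abs{V'} \le 1/R, \qquad\text{where } V' := (\partial_t + i\D)V .
$$
Then $\abs{\int_I\int\J\cdot V\,dx\,dt} \lesssim \lambda_*^C\,R\,\sigma(R)$.
\end{lemma}

\begin{proof}
We use the splitting of $\phi$ into electron and positron parts from \cite{BMS}, followed by a normal form transformation as in Shatah \cite{Sh}. Put
$$
  \phi^\pm = \tfrac12\left(\phi \pm i\jb{\nabla}^{-1}D_0\phi\right).
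$$
Then $\phi = \phi^+ + \phi^-$ and $\Lp{\phi^\pm}{2} \lesssim 1$. By \eqref{KGM}, $\partial_t\phi^\pm = \mp i\jb{\nabla}\phi^\pm + \mathcal N^\pm$, where
$$
  2\mathcal N^\pm = -iA_0\phi \pm i\jb{\nabla}^{-1}\left(-iA_0D_0\phi + 2i\dv(\A\phi) - \abs{\A}^2\phi\right).
$$
Estimate $A_0\phi$ and $\A\phi$ in $L^2$, and $A_0D_0\phi$ and $\abs{\A}^2\phi$ in $L^{3/2} \subset H^{-1}$. By \eqref{basic} and H\"older's inequality, this gives
\begin{equation}\label{Nbound}
  \Lp{\mathcal N^\pm}{2} \lesssim \Lp{\phi}{3}.
\end{equation}

\paragraph{Reduction to bounded frequencies.}
We have $\J = \Im(\phi\overline{\nabla\phi}) - \A\abs{\phi}^2$, and the last term has $L^1$ norm at most $\Lp{\A}{6}\Lp{\phi}{2}\Lp{\phi}{3} \lesssim \Lp{\phi}{3}$. Let $\mathcal B(u_1,u_2) = \int V\cdot u_1\overline{\nabla u_2}\,dx$. As $\dv V = 0$, the derivative can be moved to either factor. Hence $\int V\cdot\Im(\phi\overline{\nabla\phi})\,dx = -i\mathcal B(\phi,\phi)$, and
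$$
  \abs{\mathcal B(u_1,u_2)} \le \min\left(\Lp{u_1}{2}\Lp{\nabla u_2}{2},\ \Lp{\nabla u_1}{2}\Lp{u_2}{2}\right).
$$
For a parameter $K \ge 1$ let $S_K = \chi(\D/K)$. Since $\Lp{\phi - S_K\phi}{2} \lesssim 1/K$, we obtain at each time
\begin{equation}\label{truncation}
  \Bigl\vert\int\J\cdot V\,dx + i\sum_{\iota,\iota' = \pm}\mathcal B(S_K\phi^\iota,S_K\phi^{\iota'})\Bigr\vert
  \lesssim \frac1K + \Lp{\phi}{3}.
\end{equation}

\paragraph{The normal form.}
For a symbol $m \in C_c^\infty(\R^6;\C^3)$ define
$$
  \mathcal B_m(V,u_1,u_2) = (2\pi)^{-6}\iint m(\xi,\xi')\cdot\widehat V(\xi' - \xi)\,\widehat{u_1}(\xi)\,\overline{\widehat{u_2}(\xi')}\,d\xi\,d\xi' .
$$
By Fourier inversion of $m$, this is a superposition of the integrals $\int V(x)u_1(x + y)\overline{u_2(x + y')}\,dx$, with a weight whose $L^1$ norm is $\lesssim \norm{m}_{H^4(\R^6)}$. Thus
\begin{equation}\label{trilinear}
  \abs{\mathcal B_m(V,u_1,u_2)} \lesssim \norm{m}_{H^4}\Lp{V}{\infty}\Lp{u_1}{2}\Lp{u_2}{2}.
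\end{equation}
Fix the signs $\iota,\iota'$, and a function $\beta_1 \in C_c^\infty(0,\infty)$ equal to $1$ on $[1/2,2]$. Then $\mathcal B(S_K\phi^\iota,S_K\phi^{\iota'}) = \mathcal B_{m_0}(V,\phi^\iota,\phi^{\iota'})$ with
$$
  m_0 = -i\xi'\,\chi(\abs{\xi}/K)\,\chi(\abs{\xi'}/K)\,\beta_1(\abs{\xi - \xi'}/\lambda).
$$
The phase of this interaction is
$$
  \Phi = \abs{\xi - \xi'} + \iota\jb{\xi} - \iota'\jb{\xi'}.
$$
Because the mass is positive, $\Phi$ does not vanish on the support of $m_0$:
\begin{itemize}
\item If $\iota = \iota'$, then $\Phi \gtrsim \lambda K^{-2}$, since $1 - \abs{\nabla\jb{\xi}} \gtrsim K^{-2}$ for $\abs{\xi} \le 2K$.
\item If $\iota \ne \iota'$, then $\abs{\Phi} \ge \jb{\xi} - \abs{\xi} \gtrsim K^{-1}$.
\end{itemize}
So $m = m_0/\Phi$ is smooth, and $\norm{m}_{H^4} \lesssim (K\lambda_*)^C$. The equations for $V$ and $\phi^\pm$ give
\begin{multline*}
  \frac{d}{dt}\mathcal B_m(V,\phi^\iota,\phi^{\iota'}) = -i\mathcal B_{m_0}(V,\phi^\iota,\phi^{\iota'})
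  + \mathcal B_m(V',\phi^\iota,\phi^{\iota'})
  \\
  + \mathcal B_m(V,\mathcal N^\iota,\phi^{\iota'}) + \mathcal B_m(V,\phi^\iota,\mathcal N^{\iota'}).
\end{multline*}
Integrate over $I$ and use \eqref{Nbound}, \eqref{truncation} and \eqref{trilinear}. This yields
$$
  \Bigl\vert\int_I\int\J\cdot V\,dx\,dt\Bigr\vert
  \lesssim \frac RK + (K\lambda_*)^C\Bigl(1 + \int_I\Lp{\phi}{3}\,dt\Bigr).
$$
By Theorem \ref{Apriori}(i), applied on an interval of length $2R$ containing $I$, the last factor is $\lesssim R\sigma(R)$. The choice $K = \sigma(R)^{-1/(C+1)}$ completes the proof.
\end{proof}

\section{Proof of convergence in the energy norm}\label{FinalSection}

We now prove Theorem \ref{Main}. Given $\varepsilon > 0$, let $\delta$ be the number that Theorem \ref{Orth} associates with $\varepsilon^2/4$. By Theorem \ref{Apriori}(ii), $\R$ is a union of finitely many closed intervals, each of which either has length at most $\delta$ or satisfies $\Lp{\phi}{3} \le \delta$ throughout. Their number is bounded in terms of $\En_0$ and $\varepsilon$. Lemma \ref{Hilbert} applies on each of them, with $B^2 = 2\En_0$. We conclude that $\R$ is a union of at most $N(\En_0,\varepsilon)$ intervals $I_k$ such that
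\begin{equation}\label{piecewise}
  \sup_{t\in I_k}\Lp{w(t) - w_k}{2} \le \varepsilon
\end{equation}
for certain divergence free fields $w_k \in L^2(\R^3;\C^3)$.

To any divergence free $w_* \in L^2(\R^3;\C^3)$ associate the free wave $\A_* = \D^{-1}\Im(e^{it\D}w_*)$, which satisfies $\partial_t\A_* = \Re(e^{it\D}w_*)$. Then $(\E_*,\B_*) = (-\partial_t\A_*,\curl\A_*)$ is a vacuum field, and by \eqref{wDef}
\begin{equation}\label{isometry}
  \Lp{\Proj\E(t) - \E_*(t)}{2}^2 + \Lp{\B(t) - \B_*(t)}{2}^2 = \Lp{w(t) - w_*}{2}^2 .
\end{equation}
Thus \eqref{piecewise} is the second assertion of the theorem.

For every $\varepsilon$, one of the intervals $I_k$ is unbounded above. Hence $w(t)$ is Cauchy in $L^2$ as $t \to +\infty$. Let $w_*$ be its limit, and let $(\E_{\rm out},\B_{\rm out})$ be the associated vacuum field. The remaining part of the electric field is $\E - \Proj\E = \nabla A_0$, and by \eqref{basic} and Theorem \ref{Apriori}(ii),
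$$
  \Lp{\nabla A_0(t)}{2} \lesssim \Lp{\phi(t)}{3} \longrightarrow 0 .
$$
Together with \eqref{isometry}, this proves \eqref{scattering}. The vacuum field is unique because the difference of two vacuum fields has constant $L^2$ norm. The case $t \to -\infty$ is identical. \qed

\begin{thebibliography}{99}

\bibitem{BMS} P. Bechouche, N. Mauser and S. Selberg, \emph{Nonrelativistic limit of Klein-Gordon-Maxwell to Schr\"odinger-Poisson}, Amer. J. Math. 126 (2004).

\bibitem{Bo} J. Bourgain, \emph{Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case}, J. Amer. Math. Soc. 12 (1999).

\bibitem{Chen} X. Chen, \emph{Asymptotics and scattering for massive Maxwell-Klein-Gordon equations}, arXiv:2309.15834.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$}, Ann. of Math. 167 (2008).

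\bibitem{EM} D. Eardley and V. Moncrief, \emph{The global existence of Yang-Mills-Higgs fields in 4-dimensional Minkowski space, I and II}, Comm. Math. Phys. 83 (1982).

\bibitem{FWY} A. Fang, Q. Wang and S. Yang, \emph{Global solution for massive Maxwell-Klein-Gordon equations with large Maxwell field}, arXiv:1902.08927.

\bibitem{GS} R. Glassey and W. Strauss, \emph{Decay of a Yang-Mills field coupled to a scalar field}, Comm. Math. Phys. 67 (1979).

\bibitem{KM} S. Klainerman and M. Machedon, \emph{On the Maxwell-Klein-Gordon equation with finite energy}, Duke Math. J. 74 (1994).

\bibitem{KWY} S. Klainerman, Q. Wang and S. Yang, \emph{Global solution for massive Maxwell-Klein-Gordon equations}, arXiv:1801.10380.

\bibitem{KT} A. N. Kolmogorov and V. M. Tikhomirov, \emph{$\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces}, Uspekhi Mat. Nauk 14 (1959).

\bibitem{MN} N. Masmoudi and K. Nakanishi, \emph{Nonrelativistic limit from Maxwell-Klein-Gordon and Maxwell-Dirac to Poisson-Schr\"odinger}, Int. Math. Res. Not. (2003).

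\bibitem{Mo} C. Morawetz, \emph{Time decay for the nonlinear Klein-Gordon equation}, Proc. Roy. Soc. A 306 (1968).

\bibitem{Na} K. Nakanishi, \emph{Energy scattering for nonlinear Klein-Gordon and Schr\"odinger equations in spatial dimensions 1 and 2}, J. Funct. Anal. 169 (1999).

\bibitem{Ps1} M. Psarelli, \emph{Asymptotic behavior of the solutions of Maxwell-Klein-Gordon field equations in 4-dimensional Minkowski space}, Comm. Partial Differential Equations 24 (1999).

\bibitem{Ps2} M. Psarelli, \emph{Time decay of Maxwell-Klein-Gordon equations in 4-dimensional Minkowski space}, Comm. Partial Differential Equations 24 (1999).

\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein-Gordon equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{Tao} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).

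\bibitem{YY} S. Yang and P. Yu, \emph{On global dynamics of the Maxwell-Klein-Gordon equations}, arXiv:1804.00078.

\end{thebibliography}

\end{document}
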